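\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\mdr}{mdr}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm0}{Theorem}
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rem0}[thm0]{Remark}

\title{Pencils and cyclic covers of $\PP^2$ of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C$ be a reduced plane curve of degree $d$ with arbitrary singularities. We prove that one pencil accounts for all the roots of large order of the Alexander polynomial of $C$, unless the total Tjurina number of $C$ is close to $\frac34d^2$. The threshold for the order depends neither on $d$ nor on the singularities. The exception is real: there are irreducible curves with roots of arbitrarily large order which come from no pencil.
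\end{abstract}
\maketitle

\section*{Introduction}

Let $C=\{Q=0\}\subset\PP^2$ be a reduced complex curve of degree $d$. Artal, Cogolludo and Tokunaga \cite{act} proved, for certain curves with two components, that dihedral covers of large order force $C$ to lie in a pencil. How large the order must be depends on the curve. We ask the same question for irregular cyclic covers, that is, for the roots of the Alexander polynomial $\Delta_C$, and we look for a threshold which does not depend on the curve.

The question goes back to de Franchis, who showed that an irregular double plane carries an irrational pencil. This fails for cyclic covers of higher degree, see \cite{cc,tokunaga}. Kulikov \cite{kulikov} described the equations of the irreducible curves whose cyclic covers have Albanese dimension one. Cogolludo and Libgober \cite{cl} related roots of order $3$, $4$ and $6$ to elliptic pencils, under restrictions on the singularities. In \cite{acl} one finds sufficient conditions for a pencil in terms of local Albanese varieties, and a cyclic multiple plane birational to the Jacobian of a curve of genus two. The structure theory of characteristic varieties \cite{acm} gives pencils for components of positive dimension, but not for isolated points, and for an irreducible curve all points are isolated. For line arrangements, Xie, Yu and Zheng \cite{xyz} recently proved that roots of order greater than $5$ occur only when the lines are concurrent.

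We need some notation. Let $X$ be an equivariant resolution of the surface $w^d=Q$ in $\PP^3$, and let $T$ be the automorphism $w\mapsto e^{2\pi i/d}w$. By a \emph{pencil} of $X$ we mean a morphism $\phi:X\to\Gamma$ with connected fibers onto a curve of positive genus, such that $T$ descends to $\Gamma$. It induces a pencil of plane curves $\PP^2\dashrightarrow\Gamma/T=\PP^1$, and every component of $C$ lies in a member. A root $\zeta\ne1$ of $\Delta_C$ \emph{comes from} $\phi$ if the whole $\zeta$-eigenspace of $T^*$ on $H^1(X,\CC)$ lies in $\phi^*H^1(\Gamma,\CC)$.

Let $\tau(C)$ be the sum of the Tjurina numbers of the singular points of $C$. Let $\mdr(C)$ be the least degree of a non-zero \emph{syzygy}, that is, of a triple of forms of equal degree with $A_1Q_x+A_2Q_y+A_3Q_z=0$.

For $n\notin\{1,2,3,4,6\}$, let $a_1(n)>a_2(n)$ be the two largest irreducible fractions with denominator $n$ which are less than $\frac12$. Put
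$$\varepsilon(n):=\tfrac12-a_2(n).$$
Then $\varepsilon(n)=O(\log n/n)$, see Lemma~\ref{lem:eps}.

\begin{thm0}\label{thm:main}
Let $0<\varepsilon<\frac12$, and suppose that $\Delta_C$ has roots whose orders $n$ satisfy $\varepsilon(n)\le\varepsilon$. Then either all these roots come from one and the same pencil, or
\begin{equation}\label{window}
\frac34-\varepsilon-\varepsilon^2<\frac{\tau(C)}{d^2}<\frac34+\varepsilon^2
\qquad\text{and}\qquad
\left|\frac{\mdr(C)}{d}-\frac12\right|<\varepsilon .
\end{equation}
\end{thm0}

Thus the existence of a pencil can be read off from $\Delta_C$ and a sum of local invariants. For weighted homogeneous singularities no condition on $\tau(C)$ is needed.

\begin{thm0}\label{thm:wh}
Suppose that every singular point of $C$ is analytically weighted homogeneous. Let $k$ be the largest index of a point of type $A_k$ or $D_k$ on $C$, with $k=0$ if there is none. Then all the roots of $\Delta_C$ of order greater than $\max(60,2k+2)$, if there are any, come from one and the same pencil.
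\end{thm0}

For irreducible curves the pencil gives an equation.

\begin{cor0}\label{cor:main}
Let $C$ be irreducible. Suppose that $\Delta_C$ has roots as in Theorem~{\rm\ref{thm:main}} and that \eqref{window} fails, or that $C$ is as in Theorem~{\rm\ref{thm:wh}} and has roots of the orders considered there. Then there are coprime integers $p,q\ge2$, an integer $l\geq 1$ prime to $pq$, and forms $f,g,h$, with $f$ and $g$ coprime, such that
$$Q^lh^{pq}=f^p+g^q .$$
The roots in question are simple, and they are roots of
$$\Delta_{p,q}(t)=\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)}.$$
Moreover $\Delta_{p,q}$ divides $\Delta_C$, and $\pi_1(\PP^2\setminus C)$ surjects onto the hyperbolic triangle group of type $(p,q,pq)$.
\end{cor0}

The exception in Theorem~\ref{thm:main} cannot be removed, and the bound $2k+2$ in Theorem~\ref{thm:wh} cannot be lowered.

\begin{thm0}\label{thm:ex}
For every prime $m\ge5$ there is an irreducible curve $C_m$ of degree $2m$ whose singularities are $3(m-1)$ points of type $A_{m-1}$, such that $\Delta_{C_m}$ is the cyclotomic polynomial $\Phi_{2m}$ and $X$ has no pencil. For these curves $\tau(C_m)/d^2=\frac34(1-\frac1m)^2$.
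\end{thm0}

\begin{rem0}
These results do not give a complete classification. We do not determine all the curves satisfying \eqref{window} which have a root of large order not coming from a pencil. The curves $C_m$ acquire a pencil on a triple cover of $\PP^2$. We do not know whether a cover of bounded degree always suffices.
\end{rem0}

The idea is to replace a root of large order by Galois conjugates close to $-1$. The corresponding holomorphic $1$-forms give syzygies of degree at most about $d/2$. Either these syzygies are proportional, which gives a pencil, or they almost determine the Chern classes of the syzygy bundle.

\section{Preliminaries}

\subsection{Cohomology of the cyclic cover}
\mbox{}

The surface $w^d=Q$ is normal, and it is singular only over the singular points of $C$. We choose $X$ isomorphic to it elsewhere, and we denote the projection by $\pi:X\to\PP^2$. The open set $F=X\setminus\pi^{-1}(C)$ is the Milnor fiber $\{Q=1\}\subset\CC^3$, and $\Delta_C$ is the characteristic polynomial of $T^*$ on $H^1(F,\CC)$.

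For $a\in\frac1d\ZZ\cap[0,1)$, let $H_a\subset H^1(X,\CC)$ be the eigenspace of $T^*$ with eigenvalue $e^{2\pi ia}$. Let $\Omega_a\subset H_a$ be the subspace of holomorphic forms. We call $a$ the \emph{exponent} of these forms. Since $X/T$ is rational, $H_0=0$. For $a\neq0$, the Hodge decomposition gives
\begin{equation}\label{hodge}
H_a=\Omega_a\oplus\overline{\Omega_{1-a}} .
\end{equation}

The next fact is well known, see \cite{libgober}.

\begin{lem}\label{lem:mult}
For $a\ne0$, the multiplicity of $e^{2\pi ia}$ as a root of $\Delta_C$ is $\dim H_a$.
\end{lem}

\begin{proof}
The map $H^1(X,\CC)\to H^1(F,\CC)$ is injective. Its cokernel is the space of linear relations among the classes of the components of $\pi^{-1}(C)$. The non-exceptional components are fixed by $T$, so an eigenvector with eigenvalue different from $1$ involves only exceptional curves. Their classes are independent, because their intersection matrix is negative definite.
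\end{proof}

\subsection{Irrational pencils}
\mbox{}

We use the theorem of Castelnuovo and de Franchis in the following form, see \cite{catanese}. Let $V\subset H^0(X,\Omega^1_X)$ have dimension at least two, and suppose that $\alpha\wedge\beta=0$ for all $\alpha,\beta\in V$. Then there is a morphism $\phi:X\to\Gamma$ with connected fibers onto a curve of genus at least two, such that $V\subset\phi^*H^0(\Gamma,\Omega^1_\Gamma)$.

\begin{lem}\label{lem:cdf}
Let $\mathcal N$ be a non-empty set of orders of roots of $\Delta_C$, with $\varepsilon(n)\le\varepsilon$ for all $n\in\mathcal N$. Then one of the following holds.
\begin{enumerate}[\rm(1)]
\item All the roots with order in $\mathcal N$ come from one pencil $\phi:X\to\Gamma$, and $\Gamma$ has genus at least two.
\item There are $\alpha\in\Omega_a$ and $\beta\in\Omega_b$ with $\alpha\wedge\beta\ne0$, where $a,b\ge\frac12-\varepsilon$ and the reduced denominators of $a$ and $b$ belong to $\mathcal N$.
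\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the sum of the spaces $\Omega_a$ for which $a\ge\frac12-\varepsilon$ has reduced denominator in $\mathcal N$. Fix $n\in\mathcal N$ and write $a_i=a_i(n)$. The group $\mathrm{Aut}(\CC)$ acts on $H^1(X,\QQ)\otimes\CC$ and permutes transitively the spaces $H_a$ with reduced denominator $n$. Hence $H_{a_1}$ and $H_{a_2}$ are non-zero. The four exponents $a_1$, $a_2$, $1-a_1$, $1-a_2$ are distinct, and each is at least $\frac12-\varepsilon$. By \eqref{hodge}, $\dim V\ge2$.

Suppose that (2) fails. Then the wedge product vanishes on $V$, and we obtain $\phi:X\to\Gamma$ as above. As $V$ is stable under $T^*$, the automorphism $T$ permutes the fibers of $\phi$. Thus $\phi$ is a pencil. The subspace $\phi^*H^1(\Gamma,\CC)$ is defined over $\QQ$, and it contains $H_{a_1}$ by \eqref{hodge}. Therefore it contains every $H_a$ with reduced denominator $n$.
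\end{proof}

\subsection{The numbers $\varepsilon(n)$}
\mbox{}

\begin{lem}\label{lem:eps}
Let $\ell$ be the least odd prime which does not divide $n$. Then $\varepsilon(n)\le\ell/2n$ if $n$ is odd, $\varepsilon(n)\le\ell/n$ if $4\mid n$, and $\varepsilon(n)\le4/n$ otherwise. In particular $\varepsilon(n)=O(\log n/n)$, and $\varepsilon(n)\le\frac1{10}$ for $n>60$.
\end{lem}

\begin{proof}
In the three cases, the following pairs of integers are prime to $n$:
$$\tfrac{n-1}2,\ \tfrac{n-\ell}2;\qquad \tfrac n2-1,\ \tfrac n2-\ell;\qquad \tfrac n2-2,\ \tfrac n2-4 .$$
This gives the bounds. All the odd primes below $\ell$ divide $n$, so $\ell=O(\log n)$ by Chebyshev's estimate.

Let $n>60$. The last assertion is clear if $\ell\le5$ or $n\equiv2\bmod4$. If $\ell=7$, then $15\mid n$ and $n\ge75$. If $\ell\ge11$, the preceding prime $\ell'$ exceeds $\ell/2$, and $15\ell'\mid n$. Hence $n>7\ell$, and $n>28\ell$ when $4\mid n$.
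\end{proof}

\section{Certain syzygies of the Jacobian ideal}

The relation between the cohomology of the Milnor fiber and syzygies has been used extensively by Dimca and Sticlaru, see \cite{ds}. We prove directly the version that we need, since we must keep track of wedge products. Two syzygies are called \emph{independent} if they are linearly independent over $\CC(x,y,z)$.

\begin{lem}\label{lem:syz}
Let $\alpha\in\Omega_a$ and $\beta\in\Omega_b$ satisfy $\alpha\wedge\beta\ne0$.
\begin{enumerate}[\rm(1)]
\item There are two independent syzygies, of degrees $(1-a)d-2$ and $(1-b)d-2$.
\item There is a non-zero form $R$ of degree $(1-a-b)d-3$ such that, in affine coordinates, $\alpha\wedge\beta=Q^{a+b-1}R\,dx\wedge dy$. Here $Q^{1/d}$ stands for $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $a=j/d$ with $0<j<d$. The form $(w/z)^{-j}\alpha$ is invariant under $T$, so it is the pull-back of a rational $1$-form $\eta_z$ on $\PP^2$. Regard $\eta:=z^{-j}\eta_z$ as a rational form on $\CC^3$. It satisfies $\alpha=w^j\eta$, so it does not depend on the choice of the coordinate $z$. It is homogeneous of weight $-j$, and $\iota_e\eta=0$ for the Euler field $e$. It is regular outside $\{Q=0\}$, because $\pi$ is \'etale over $\PP^2\setminus C$.

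Near a smooth point of $C$ with $z\ne0$, take coordinates $(u,v)$ with $u=Q/z^d$. Then $s=w/z$ and $v$ are coordinates on $X$, and $u=s^d$. If $\eta_z=c_1\,du+c_2\,dv$, then
$$\alpha=d\cdot s^{j+d-1}c_1\,ds+s^jc_2\,dv .$$
Since $j<d$, the function $c_2$ is regular, and $c_1$ has at most a simple pole along $u=0$. In other words, $\eta_z$ is logarithmic along $C$.

It follows that $dQ\wedge\eta$ is regular in codimension one. Hence
$$dQ\wedge\eta=A_1\,dy\wedge dz+A_2\,dz\wedge dx+A_3\,dx\wedge dy$$
for forms $A_i$ of degree $d-j-2$. Taking the product with $dQ$ shows that $(A_1,A_2,A_3)$ is a syzygy. We recover $\eta$ from it by $\iota_e(dQ\wedge\eta)=d\cdot Q\,\eta$.

Let $\eta'$ correspond to $\beta$ in the same way. If the two syzygies were dependent, then $\eta\wedge\eta'$ would vanish. This proves (1). The form $\eta\wedge\eta'$ is killed by $\iota_e$ and has at most a simple pole along $Q=0$. So it equals $(R/Q)\,\iota_e(dx\wedge dy\wedge dz)$ for a polynomial $R$, and (2) follows by comparing weights.
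\end{proof}

The upper bound for $\tau(C)$ in the next lemma is due to du Plessis and Wall \cite{dpw}.

\begin{lem}\label{lem:chern}
Let $\theta$ be a syzygy of degree $r=\mdr(C)$, and let $\theta'$ be a syzygy of degree $r'$ independent of $\theta$. Then $r+r'\ge d-1$, and
$$(d-1)^2-rr'\ \le\ \tau(C)\ \le\ (d-1)^2-r(d-1-r).$$
\end{lem}

\begin{proof}
The partial derivatives of $Q$ generate an ideal sheaf $\mathcal I$ of colength $\tau(C)$. The kernel $\EE$ of $\OO^3\to\mathcal I(d-1)$ is a vector bundle of rank two, with $c_1=1-d$ and $c_2=(d-1)^2-\tau(C)$. The syzygy $\theta$ is a section of $\EE(r)$. By the minimality of $r$, its zero scheme $Z$ is finite and its three entries have no common factor. We have an exact sequence
$$0\longrightarrow\OO\overset{\theta}{\longrightarrow}\EE(r)\longrightarrow\mathcal I_Z(2r-d+1)\longrightarrow0,$$
and
$$\operatorname{length}Z=c_2(\EE(r))=(d-1)^2-\tau(C)-r(d-1-r).$$
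As the length is non-negative, the upper bound follows.

The syzygy $\theta'$ gives a non-zero section $G$ of $\mathcal I_Z(r+r'-d+1)$. Hence $r+r'\ge d-1$. The entries of $\theta$ are sections of $\mathcal I_Z(r)$, and a general linear combination of them is prime to $G$. By B\'ezout's theorem, $\operatorname{length}Z\le r(r+r'-d+1)$. This is the lower bound.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:wh}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:cdf} to the set of all orders $n$ of roots of $\Delta_C$ with $\varepsilon(n)\le\varepsilon$. In case (1) we are done. In case (2), Lemma~\ref{lem:syz} gives two independent syzygies of degrees at most
$$s:=\left(\tfrac12+\varepsilon\right)d-2 .$$
A non-zero syzygy of degree $r=\mdr(C)$ is independent of at least one of them. So Lemma~\ref{lem:chern} applies with $r\le r'\le s$. It gives $d-1-s\le r\le s$, that is,
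$$\left|r-\tfrac{d-1}2\right|\le\varepsilon d-\tfrac32 .$$
Hence $|r-d/2|<\varepsilon d$ and $\varepsilon d\ge\frac32$. The same lemma gives
\begin{align*}
\tau(C)&\le\tfrac34(d-1)^2+\left(r-\tfrac{d-1}2\right)^2<\left(\tfrac34+\varepsilon^2\right)d^2,\\
\tau(C)&\ge(d-1)^2-s^2=\left(\tfrac34-\varepsilon-\varepsilon^2\right)d^2+4\varepsilon d-3 .
\end{align*}
Since $4\varepsilon d>3$, we obtain \eqref{window}.
\end{proof}

We turn to weighted homogeneous singularities. At such a point there are analytic coordinates $(x,y)$ in which $C$ has an equation
\begin{equation}\label{local}
f=x^iy^j\prod_{\nu=1}^{l}(x^q-\lambda_\nu y^p),\qquad i,j\in\{0,1\}.
\end{equation}
Here $p\le q$ are coprime positive integers, and the $\lambda_\nu$ are distinct and non-zero. If $x$ and $y$ have weights $p$ and $q$, then $f$ has degree $D=ip+jq+lpq$. At a node we take $p=q=1$.

\begin{prop}\label{prop:wh}
Suppose that all the singular points of $C$ are weighted homogeneous. Let $\alpha\in\Omega_a$ and $\beta\in\Omega_b$ satisfy $\alpha\wedge\beta\ne0$. Then $C$ has a singular point at which
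$$aD\in\ZZ\qquad\text{and}\qquad\frac{p+q}{D}>\min(a,b).$$
\end{prop}

\begin{proof}
Let $\omega\in H^2(X,\mathbb R)$ be the class of $\sqrt{-1}\,\alpha\wedge\bar\alpha$. For an irreducible curve $E\subset X$ we have $\omega\cdot E\ge0$, with equality exactly when $\alpha|_E=0$. In particular $\delta:=\omega\cdot\pi^*L>0$ for a general line $L$. The non-exceptional components of $\pi^{-1}(C)$ are fixed pointwise by $T$, so $\alpha$ restricts to zero on them.

Let $R$ be as in Lemma~\ref{lem:syz}(2). Write $v_E(Q)$ and $v_E(R)$ for the multiplicities of $E$ in the pull-backs of the divisors of $Q$ and $R$. Summing over the exceptional curves $E$, we get
$$d\,\delta=\sum_E v_E(Q)\,\omega\cdot E,\qquad (\deg R)\,\delta\ge\sum_E v_E(R)\,\omega\cdot E .$$
Since $\deg R<(1-a-b)d$, there is an exceptional curve $E$ with
\begin{equation}\label{E}
\alpha|_E\ne0\qquad\text{and}\qquad v_E(R)<(1-a-b)\,v_E(Q).
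\end{equation}
We show that the point $\pi(E)$ has the required properties.

Take coordinates as in \eqref{local}. From now on we divide all weights by $D$, so that they are the eigenvalues of the Lie derivative along $\xi=(px\,\partial_x+qy\,\partial_y)/D$. Near $\pi(E)$ the cover is obtained by adjoining $f^{1/d}$. By the proof of Lemma~\ref{lem:syz}, we have $\alpha=f^a\eta$ with $\eta$ logarithmic along $C$. Hence $f\eta$ and $g:=\iota_\xi\eta$ are holomorphic.

Expand $\eta=\sum\eta_\nu$ and $g=\sum g_\nu$ by weight, with $\nu\in\frac1D\ZZ$. Each form $f^a\eta_\nu$ is closed, so Cartan's formula gives
$$(a+\nu)f^a\eta_\nu=d(f^ag_\nu).$$
For $\nu<0$ we have $g_\nu=0$, and so $\eta_\nu=0$ unless $\nu=-a$. Therefore
\begin{equation}\label{split}
\alpha=\alpha_0+d(f^au),\qquad \alpha_0:=f^a\eta_{-a},\qquad u:=\sum_{\nu\ge0}\frac{g_\nu}{a+\nu}.
\end{equation}
The function $u$ is holomorphic. The form $\alpha_0$ is closed and algebraic, has weight zero, and satisfies $\iota_\xi\alpha_0=0$. The function $f^au$ is holomorphic near $E$ and vanishes on $E$. Thus $\alpha_0$ is holomorphic near $E$, and $\alpha_0|_E=\alpha|_E\ne0$. In particular $\eta_{-a}\ne0$, which gives $aD\in\ZZ$.

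\begin{claim}
The function $t=x^q/y^p$ is not constant on $E$.
\end{claim}

Indeed, $\iota_\xi\alpha_0=0$ gives $\alpha_0=c\,dt$, and $c$ is algebraic over $\CC(t)$ because $\alpha_0$ is closed. So $\alpha_0$ is the pull-back of a rational form on the smooth projective curve $B$ with function field $\CC(t,c)$. The map to $B$ is holomorphic at a general point of $E$. If $t$ were constant on $E$, possibly with value $\infty$, then $E$ would be mapped to a point of $B$. The form on $B$ would be regular at that point, since a pole pulls back to a pole. Hence $\alpha_0|_E=0$, a contradiction.

By the Claim, $v_E(x):v_E(y)=p:q$, and monomials of equal weight cannot cancel along $E$. So $v_E(R)/v_E(Q)$ is the least weight $\ord R$ of a term in the local expansion of $R$. By \eqref{E} and Lemma~\ref{lem:syz}(2), the least weight of a term of $\alpha\wedge\beta$ is
$$a+b-1+\ord R+\frac{p+q}D<\frac{p+q}D .$$
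On the other hand, $\beta$ has a decomposition $\beta_0+d(f^bu')$ like \eqref{split}. We have $\alpha_0\wedge\beta_0=0$, since both forms are killed by $\iota_\xi$. All the other terms of $\alpha\wedge\beta$ have weight at least $\min(a,b)$. The inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wh}]
Let $\mathcal N$ be the set of orders greater than $\max(60,2k+2)$ of roots of $\Delta_C$. By Lemma~\ref{lem:eps}, we may apply Lemma~\ref{lem:cdf} with $\varepsilon=\frac1{10}$. We must exclude case (2). In that case, Proposition~\ref{prop:wh} gives a singular point \eqref{local} and some $n\in\mathcal N$ with
$$n\mid D\qquad\text{and}\qquad D<\tfrac52(p+q).$$
As $D>60$, this point is not a node, so $l\ge1$.

Suppose that $lp+j\ge3$. Then $\max(p,3)\,q\le D<\frac52(p+q)$. This is impossible for $p\ge5$. It gives $q<7$ for $p=4$, and $q<15$ for $p\le3$. Hence $p+q\le17$ and $D<43$, a contradiction.

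So $lp+j\le2$. If $p=2$, then $l=1$ and $j=0$. The point is then of type $A_{q-1}$ with $D=2q$, or of type $D_{q+2}$ with $D=2q+2$. If $p=1$, then $l+j=2$, since the point is singular and is not a node. It is then of type $A_{2q-1}$ with $D=2q$, or of type $D_{2q+2}$ with $D=2q+1$. In all four cases $n\le D\le2k+2$, contrary to the choice of $\mathcal N$.
\end{proof}

\section{Pencils and fundamental groups}

We now pass from an irrational pencil to an equation. The argument follows the lines of \cite{kulikov,cl}.

\begin{prop}\label{prop:eq}
Let $C$ be irreducible and let $\phi:X\to\Gamma$ be a pencil. Then there are coprime integers $p,q\ge2$ such that $\Gamma\to\Gamma/T$ has degree $pq$ and exactly three branch points, with indices $pq$, $p$ and $q$. The corresponding members of the pencil of plane curves have equations $Q^lh^{pq}$, $f^p$ and $g^q$, with $l$ prime to $pq$.
\end{prop}

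\begin{proof}
Let $N$ be the order of $T$ on $\Gamma$, and let $\rho:\PP^2\dashrightarrow\Gamma/T=\PP^1$ be the induced map. A general member of $\rho$ is the image of a general fiber of $\phi$, so it is irreducible.

Choose a non-zero $\psi\in\CC(\Gamma)$ with $T^*\psi=e^{2\pi i/N}\psi$. Then $\psi^N$ is a function on $\PP^1$. Let $t_0,\dots,t_s$ be the points where its order $n_i$ is not divisible by $N$. These are the branch points, and their indices are $e_i=N/\gcd(N,n_i)$. As $\Gamma$ has positive genus, $s\ge2$.

The function $\phi^*\psi$ is the product of $(w/z)^{d/N}$ and a function on $\PP^2$. Let $F_i$ be the member of $\rho$ over $t_i$. Taking the divisor of $\phi^*\psi^N$ on $\PP^2$, we get
$$\sum_i n_iF_i\equiv C\pmod N .$$
Distinct members have no common component. So $C$ lies in exactly one $F_i$, say in $F_0$ with multiplicity $l$, and $n_0l\equiv1\pmod N$. Hence $e_0=N$, and the other components of $F_0$ have multiplicities divisible by $N$. For $i\ge1$, the divisor $F_i$ is divisible by $e_i$.

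Consider the orbifold $\PP^1$ with weights $e_1,\dots,e_s$ at $t_1,\dots,t_s$. Unless $s=2$ and $\gcd(e_1,e_2)=1$, its fundamental group has a non-trivial finite quotient. This gives a connected cover $\Gamma'\to\PP^1$ of degree greater than one, branched only over $t_1,\dots,t_s$, with indices dividing the $e_i$. Its normalized pull-back by $\rho$ is unramified over $\PP^2$ minus a finite set, and is therefore trivial. So $\rho$ factors through $\Gamma'$, which contradicts the irreducibility of a general member.

Thus $s=2$, and $p:=e_1$ and $q:=e_2$ are coprime. Finally, $n_0\equiv-n_1-n_2$ generates $\ZZ/N$, so $N=pq$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In both cases the roots in question come from a pencil $\phi:X\to\Gamma$, and $\Gamma$ has genus at least two. The three members in Proposition~\ref{prop:eq} satisfy a linear relation. After rescaling $f$ and $g$, it reads $Q^lh^{pq}=f^p+g^q$.

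For a cyclic cover of $\PP^1$ with three branch points, a character occurs in $H^1$ exactly when it is non-trivial on the three inertia groups, and then it occurs once. Hence the characteristic polynomial of $T^*$ on $H^1(\Gamma,\CC)$ is $\Delta_{p,q}$. Together with Lemma~\ref{lem:mult}, this gives the assertions on the roots.

By \cite[\S4]{act}, a pencil with irreducible general member induces an epimorphism from $\pi_1(\PP^2\setminus C)$ onto the orbifold group determined by its multiple fibers in $\PP^2\setminus C$. Here that group surjects onto the triangle group of type $(p,q,pq)$. The latter is hyperbolic because $\Gamma$ has genus at least two.
\end{proof}

\section{Examples}

We prove Theorem~\ref{thm:ex}. We use two classical facts about $\Delta_C$. First, if $C$ is irreducible, then $\Delta_C$ divides the product of the local Alexander polynomials of its singular points \cite{libgober}. Second, let $\mathcal J(aC)$ denote the multiplier ideal, and put
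$$h(a):=\dim H^1\bigl(\PP^2,\mathcal J(aC)(ad-3)\bigr),\qquad a\in\tfrac1d\ZZ\cap(0,1).$$
Then $\dim H_a=h(a)+h(1-a)$, see \cite{esnault,naie}.

Let $m\ge5$ be a prime. We start from the equation of Persson's curve \cite{persson},
$$S=x^{2m}+y^{2m}+z^{2m}-2(x^my^m+y^mz^m+z^mx^m).$$
It is symmetric, so $S=P(\sigma_1,\sigma_2,\sigma_3)$, where the $\sigma_i$ are the elementary symmetric functions. Let $E_1,E_2,E_3$ be general ternary forms of degrees $1,2,3$, and define the curve of degree $2m$
$$C_m:=\{P(E_1,E_2,E_3)=0\}.$$

\begin{lem}\label{lem:sing}
The curve $C_m$ is reduced and irreducible. Its singular points are of type $A_{m-1}$, and they form a transversal complete intersection of curves of degrees $3$ and $m-1$.
\end{lem}

\begin{proof}
We first describe the surface $\{P=0\}\subset\CC^3\setminus\{0\}$. The surface $\{S=0\}$ is smooth where $xyz\ne0$, since there it is an \'etale cover of a non-degenerate quadric cone. The identity
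$$S=(y^m-z^m)^2+x^m(x^m-2y^m-2z^m)$$
shows that it meets $x=0$ along the lines $y=\zeta z$, where $\zeta^m=1$. Away from the origin, it is locally a product of such a line with an $A_{m-1}$ curve singularity. The same holds for the other coordinate planes.

The map $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ is a local isomorphism where $x,y,z$ are distinct. No point with $x=y=z\ne0$ lies on $\{S=0\}$. Near a point with $y=z\ne x$, the functions $x$, $y+z$ and $(y-z)^2$ are coordinates on the target of $\sigma$. On $y=z$ we have $S=x^m(x^m-4y^m)$. If $x^m=4y^m\ne0$, then $\partial S/\partial x\ne0$. If $x=0$ and $y=z\ne0$, then $(y^m-z^m)^2$ is a unit times the coordinate $(y-z)^2$. In both cases $\{P=0\}$ is smooth at the image point.

Thus $\{P=0\}$ is singular only along the $(m-1)/2$ curves
$$\sigma_3=0,\qquad\sigma_1^2=(2+\zeta+\zeta^{-1})\,\sigma_2\qquad(\zeta^m=1,\ \zeta\ne1),$$
and its transversal type there is $A_{m-1}$.

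General forms $E_1,E_2,E_3$ have no common zero in $\PP^2$. Their values at a given point of an affine chart can be prescribed freely. By generic smoothness, the map $(E_1,E_2,E_3)$ is therefore transversal, on each standard chart, to the smooth part of $\{P=0\}$ and to the curves above. So $C_m$ is singular exactly at the points
$$E_3=\prod_{\{\zeta,\zeta^{-1}\}}\bigl(E_1^2-(2+\zeta+\zeta^{-1})E_2\bigr)=0 .$$
This intersection is transversal, and the points are of type $A_{m-1}$. They are unibranch because $m$ is odd. Hence $C_m$ is reduced and irreducible.
\end{proof}

\begin{lem}\label{lem:alex}
We have $\Delta_{C_m}=\Phi_{2m}$.
\end{lem}

\begin{proof}
The local Alexander polynomials all equal $\Phi_{2m}$, so $\Delta_{C_m}$ is a power of $\Phi_{2m}$. The log canonical threshold of $A_{m-1}$ is $a=\frac12+\frac1m$, which has reduced denominator $2m$. Since $1-a<a$, the ideal $\mathcal J((1-a)C_m)$ is trivial, and $h(1-a)=0$.

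The ideal $\mathcal J(aC_m)$ is that of the reduced singular set, and $ad-3=m-1$. By Lemma~\ref{lem:sing} there is a Koszul resolution
$$0\to\OO(-3)\to\OO(m-4)\oplus\OO\to\mathcal J(aC_m)(m-1)\to0 .$$
It gives $h(a)=\dim H^2(\PP^2,\OO(-3))=1$.
\end{proof}

\begin{lem}\label{lem:two}
The surface $X$ associated with $C_m$ has two holomorphic $1$-forms whose wedge product is not zero.
\end{lem}

\begin{proof}
Put $f_1=x^m-y^m-z^m$ and $g_1=yz$, and define $f_2,g_2,f_3,g_3$ by cyclic permutation. Then
\begin{equation}\label{three}
S=f_i^2-4g_i^m\qquad(i=1,2,3).
\end{equation}
So each pair $(g_i,f_i)$ maps the surface $Y=\{S=1\}$ to the hyperelliptic curve $f^2=1+4g^m$. This curve has genus $(m-1)/2\ge2$, and $dg/f$ and $g\,dg/f$ are holomorphic on its smooth completion. Put $\omega_i=dg_i/(g_if_i)$. Then the forms
$$\alpha=\sum_i g_i\omega_i,\qquad\beta=\sum_i g_i^2\omega_i$$
are holomorphic on a smooth projective model of $Y$.

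We have $f_2+f_3=-2x^m$, and similarly for the other pairs. Hence, on $Y$,
$$m\sum_i\omega_i=-\frac{2\bigl(f_1\,d(x^m)+f_2\,d(y^m)+f_3\,d(z^m)\bigr)}{f_1f_2f_3}=-\frac{dS}{f_1f_2f_3}=0 .$$
Eliminating $\omega_3$, we find
$$\alpha\wedge\beta=(g_1-g_3)(g_2-g_3)(g_2-g_1)\,\omega_1\wedge\omega_2 .$$
If $\omega_1\wedge\omega_2$ vanished on $Y$, then $dg_1\wedge dg_2\wedge dS$ would vanish on $\CC^3$ by homogeneity. Then $S$ would be invariant under $(x,y,z)\mapsto(tx,ty,z/t)$, which it is not. Thus $\alpha\wedge\beta\ne0$.

The forms $\alpha$ and $\beta$ are invariant under permutations of $x,y,z$. So they descend to holomorphic forms on a smooth projective model of the quotient $\{P=1\}$. The map $(E_1,E_2,E_3):\CC^3\to\CC^3$ is finite, and it sends the Milnor fiber of $C_m$ onto $\{P=1\}$. The pull-backs of the two forms to $X$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
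Only the absence of pencils remains to be proved. By Lemmas~\ref{lem:mult} and~\ref{lem:alex}, $H^1(X,\QQ)$ is an irreducible module over $\QQ[T^*]$. If $\phi:X\to\Gamma$ were a pencil, then $\phi^*H^1(\Gamma,\QQ)$ would be a non-zero submodule, and hence the whole space. Every holomorphic $1$-form on $X$ would be pulled back from $\Gamma$. This contradicts Lemma~\ref{lem:two}.
\end{proof}

\begin{rem}
Consider the triple cover of $\PP^2$ defined by $x^3-E_1x^2+E_2x-E_3=0$. The expressions $f_1$ and $g_1$ are symmetric in $y$ and $z$, so they are defined on this cover. By \eqref{three}, the equation of $C_m$ becomes $f_1^2-4g_1^m$ there. Thus the pencil which is missing on $\PP^2$ exists on a triple cover.
\end{rem}

\end{document}
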